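# Sharp Rates for Fixed Effects Models with Sequential Moment Restrictions and Unrestricted Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** In many panels, past shocks affect both future regressors and the distribution of future shocks. Differencing removes fixed effects from a linear model under such feedback, but it is not available for a quantile restriction or a general nonlinear moment restriction. We construct an estimator for these models that needs no likelihood, stationarity or mixing, and that allows discontinuous moment functions and feedback across units. If the conditional mean of the moment function is Hölder smooth of order $r>1$, its root mean squared error is $O((NT)^{-1/2}+(T\log T)^{-r/2})$. We prove that this is the minimax rate in dynamic panel quantile regression for all $N$ and $T$, and that the worst-case diameter of the identified set is of exact order $(T\log T)^{-r/2}$. Normal inference at rate $\sqrt{NT}$ is possible in that model if and only if $N=o(T^{r-1}\log^rT)$.

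**Key words.** Fixed Effects; Feedback; Sequential Moment Restrictions; Quantile Regression; Incidental Parameters; Partial Identification; Minimax Rates

**JEL Classification:** C13, C14, C23, C31

## 1. Introduction

A bad year for a firm may change its later borrowing, the volatility of its profits, and the behavior of its trading partners. A researcher who studies the effect of debt on the lower tail of profits would rather not model these responses. She may be willing to assume only that a moment restriction holds in each period, given the past and the firm's permanent characteristics. In a linear model for the mean this is enough, because forward orthogonal deviations remove the fixed effect. For a quantile restriction, or a general nonlinear one, no such transformation is available. How much do these restrictions reveal, and how long must the panel be for standard inference?

The usual remedy is to estimate and subtract a bias of order $1/T$. This relies on a stable time series environment. To see why, let a unit have conditionally normal, centered errors. Their standard deviation is one, except that it doubles in the second half of the sample if most errors in the first half were positive. Then $\sqrt T$ times the sample median converges in law to a multiple of $(Z_1+Z_2)(1+\frac13 1\{Z_1>0\})$, where $Z_1,Z_2$ are independent standard normals. This limit has a nonzero mean. The centering error is of order $T^{-1/2}$, and it depends on an unknown feedback rule.

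We answer both questions with the feedback rule left unrestricted. Let $r>1$ be the smoothness of the conditional mean of the moment function, and put

$$b_T=(T\log T)^{-r/2}.$$

For a general class of sequential moment restrictions, we construct unit-level estimators with variance $O(1/T)$ and bias $O(b_T)$. Their average has error $O((NT)^{-1/2}+b_T)$, even when units interact through dense and endogenous networks. With independent units, its $t$-statistic is asymptotically normal when $N=o(T^{r-1}\log^rT)$. Given enough smoothness, $N$ can therefore be any power of $T$.

We then show that these rates, including the logarithms, cannot be improved. For every $T\ge2$ we construct two quantile models whose slopes differ by a constant multiple of $b_T$ and whose observed data have exactly the same distribution. The regressor may be the lagged outcome.

The estimator represents the error of a preliminary estimate as a polynomial in the unknown parameter. Each new block of observations is used to estimate one factor in every monomial. This nearly preserves the conditional mean, and it shrinks the unknown part of the polynomial by a fixed proportion. After $O(\log T)$ blocks, essentially only the observable constant term remains.

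**Literature Review**

Chamberlain (1992) and Arellano and Bover (1995) treat sequential restrictions in which the fixed effect can be transformed away. Bonhomme (2025) surveys what is known beyond these cases. Bonhomme, Dano and Graham (2023, 2025) study likelihood models with feedback, where point identification can fail for every $T$. Chernozhukov, Fernández-Val, Hahn and Newey (2013) give rates at which bounds on average effects shrink with $T$. The bias corrections of Hahn and Newey (2004), Hahn and Kuersteiner (2011) and Dhaene and Jochmans (2015) are developed for independent or stationary observations over time. Bonhomme, Jochmans and Weidner (2024) and Bonhomme, Jochmans, Newey and Weidner (2026) obtain orthogonality of arbitrary order from derivatives of a likelihood or a moment function. In our setting the moment function may be discontinuous, and its conditional Jacobian may change with the history in an unknown way.

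Fixed effects quantile regression goes back to Koenker (2004), and its dynamic version to Galvao (2011). Kato, Galvao and Montes-Rojas (2012) prove centered normality when $N^2(\log N)^3/T\to0$. Galvao, Gu and Volgushev (2020) improve this to $N/T\to0$ up to logarithms, for stationary mixing data. Galvao and Kato (2016) correct the $1/T$ bias of a smoothed estimator, and Chiang and Wu (2026) do so for the unsmoothed estimator under serial dependence. Arellano, Higgins and Weidner (2026) derive the limit law and its bias when $N/T^3\to0$. They assume six derivatives and conditionally i.i.d. observations, which excludes predetermined regressors. With six derivatives we allow $N=o(T^5\log^6T)$ and unrestricted feedback, although we need the regressors to vary within every unit.

For fixed $T$, Rosen (2012) and Khan and Tamer (2026) study partial identification under quantile restrictions that do not condition on past outcomes. The sharp results of Khan and Tamer require strict exogeneity, and they give outer bounds for predetermined regressors. We know of no earlier rate for the identified set, or for estimation, under the sequential restrictions considered here.

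We use several existing ideas. Cancelling the nuisance term of an observation with later observations is the principle of Arellano and Bover (1995). For affine moments, our recursion resembles the decorrelation method of Deshpande, Mackey, Syrgkanis and Taddy (2018). Polynomial approximation, paired with a lower bound from nearly indistinguishable priors, is due to Lepski, Nemirovski and Spokoiny (1999); see also Cai and Low (2011). We handle network feedback through one filtration for the whole cross-section, as Kuersteiner and Prucha (2020) and Possnig, Rotărescu and Song (2022) do for linear models.

Section 2 introduces the model. Section 3 defines the estimator and states the upper and lower bounds. Section 4 concludes. All proofs are in the Supplemental Note.

## 2. Sequential Moment Restrictions with Fixed Effects

### 2.1 A Nonlinear Panel Model with Feedback

We observe a vector $O_{it}$ for $i=1,\dots,N$ and $t=1,\dots,T$. Let $(\mathcal F_t)_{t=0}^T$ be a filtration, common to all units, such that $O_{it}$ is $\mathcal F_t$-measurable. It may contain unobserved variables. We write $\mathbf E_t$ for expectation given $\mathcal F_t$.

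Unit $i$ has an $\mathcal F_0$-measurable parameter $\theta_i\in\Theta=[-B,B]^d$, where $B\ge1$. Some coordinates may be common to all units, and the others are fixed effects. Put $\Theta^+=[-B-1,B+1]^d$. For a known Borel function $\psi$ with values in $\mathbf R^d$, define

$$\psi_{it}(\vartheta)=\psi(O_{it},\vartheta),\qquad \bar\psi_{it}(\vartheta)=\mathbf E_{t-1}\psi_{it}(\vartheta),\qquad\vartheta\in\Theta^+,$$

using a regular conditional distribution.

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the spectral norm. With $q=\lceil r\rceil-1$, let $[f]_r$ be the Hölder constant, with exponent $r-q$, of the $q$-th derivative of $f$. The $C^r$ norm is the largest of $[f]_r$ and the supremum norms of the derivatives of orders $0,\dots,q$. Fix $r>1$, $L\ge1$ and an integer $m\ge1$, and let $p=2r+2$.

**Assumption 2.1.** For all $i$ and $t$, the following hold almost surely.

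(i) $\bar\psi_{it}(\theta_i)=0$.

(ii) For every $\mathcal F_{t-1}$-measurable $\vartheta\in\Theta^+$, we have $\mathbf E_{t-1}|\psi_{it}(\vartheta)|^p\le L^p$ and $\mathbf E_{t-1}|\psi_{it}(\vartheta)-\psi_{it}(\theta_i)|^2\le L|\vartheta-\theta_i|$.

(iii) On the ball $|\vartheta-\theta_i|\le1/L$, the $C^r$ norm of $\bar\psi_{it}$ is at most $L$.

(iv) For $0\le t\le T-m$ and every $\mathcal F_t$-measurable $\vartheta\in\Theta^+$,

$$(\vartheta-\theta_i)^\top\,\mathbf E_t\sum_{u=t+1}^{t+m}\psi_{iu}(\vartheta)\ \ge\ |\vartheta-\theta_i|^2/L .$$

Part (i) is the sequential moment restriction. Part (ii) allows indicator functions, and part (iii) asks for smoothness of the conditional mean only. Part (iv) is an identification condition over windows of $m$ periods. Within these bounds, $\bar\psi_{it}$ may depend on $i$, $t$ and the entire history in any way.

**Assumption 2.2.** For $i\ne l$, $O_{it}$ and $O_{lt}$ are conditionally independent given $\mathcal F_{t-1}$.

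This assumption restricts only contemporaneous shocks. Each unit may respond to the past of all the others.

### 2.2 Application: Dynamic Quantile Regression

Let $\tau\in(0,1)$ and $d,m\ge2$. Consider

$$y_{it}=\alpha_i+x_{it}^\top\beta+\varepsilon_{it},\qquad P\{\varepsilon_{it}\le0\mid\mathcal F_{t-1}\}=\tau, \tag{2.1}$$

where $\beta$ is nonrandom and $z_{it}=(1,x_{it}^\top)^\top$ is $\mathcal F_{t-1}$-measurable. The regressors may include lagged outcomes, or averages of lagged outcomes over an endogenous network.

A *structure* is a joint law of the observed and latent variables, together with its filtration. Let $\mathcal Q$ be the class of structures satisfying (2.1), Assumption 2.2 with $O_{it}=(y_{it},x_{it})$, and the following conditions.

(Q1) $\theta_i=(\alpha_i,\beta^\top)^\top\in\Theta$ and $|z_{it}|\le L$.

(Q2) On $[-1/L,1/L]$, the distribution function $G_{it}$ of $\varepsilon_{it}$ given $\mathcal F_{t-1}$ has $C^r$ norm at most $L$ and derivative at least $1/L$.

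(Q3) $\mathbf E_t\sum_{u=t+1}^{t+m}z_{iu}z_{iu}^\top\succeq I/L$ for $0\le t\le T-m$.

By Lemma A.1, the moment function $\psi_{it}(\vartheta)=z_{it}(1\{y_{it}\le z_{it}^\top\vartheta\}-\tau)$ satisfies Assumption 2.1 with a larger $L$. The general model also covers instrumental variable quantile restrictions and nonlinear regressions, whenever Assumption 2.1 holds for their moment functions.

## 3. Estimation and Inference

### 3.1 Estimation

We estimate each $\theta_i$ from the data of unit $i$, and suppress $i$ for now. Fix $\kappa\in(0,1/2)$ and set

$$\sigma=\min\{\tfrac12,r-1\},\quad \gamma=\frac1{mL^3},\quad J=\lceil A\log T\rceil,\quad w=A\sqrt{J/T},\quad k=\Big\lfloor\frac{\sigma\log T}{10d}\Big\rfloor .$$

The constant $A$ and a threshold $T_0$ are chosen in the Supplemental Note. They depend only on $(d,r,m,B,L,\kappa)$. For $T<T_0$ we set $\hat\theta_i=0$.

The sample begins with $J$ pilot blocks, each made of $\ell=\lfloor\kappa T/(2mJ)\rfloor$ windows of $m$ periods. They are followed by consecutive blocks $I_1,\dots,I_J$ of lengths

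$$n_1=m\Big\lfloor\frac{(1-\kappa)T}{m}\Big\rfloor,\qquad n_j=m\Big\lfloor\frac{\kappa T(j^{-2}+J^{-1})}{4m}\Big\rfloor\quad(j\ge2).$$

The total length is at most $T$.

**Step 1 (pilot).** In each pilot block, start from $\vartheta_0=0$ and compute

$$\vartheta_{s+1}=\mathrm{proj}_\Theta\Big(\vartheta_s-\frac{L}{s+1}\Psi_s(\vartheta_s)\Big),\qquad s=0,\dots,\ell-1,$$

where $\Psi_s$ is the sum of the $\psi_t$ over window $s+1$ of the block. Let $a$ be the coordinatewise median of the $J$ final iterates.

**Step 2 (polynomial approximation).** Let $\mathsf T_n$ be the Chebyshev polynomials and $\mu$ the product of arcsine laws on $[-1,1]^d$. Define the de la Vallée Poussin operator $\Pi\varphi(v)=\int\mathsf K(v,u)\varphi(u)\,\mu(du)$, where

$$\mathsf K(v,u)=\prod_{l=1}^d\Big(1+2\sum_{n=1}^{2k-1}\min\{1,2-n/k\}\,\mathsf T_n(v_l)\mathsf T_n(u_l)\Big).$$

With $\varphi_t(u)=\psi_t(a+wu)$, form the vector polynomials

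$$S_j(v)=v-\frac{\Gamma_j}{wn_j}\sum_{t\in I_j}\Pi\varphi_t(v). \tag{3.1}$$

Here $\Gamma_j=\gamma I$ for $j\ge2$. The matrix $\Gamma_1=\Gamma$ may be any function of the unit's pilot data with $\|\Gamma\|,\|\Gamma^{-1}\|\le1/\gamma$. The default is $\gamma I$.

**Step 3 (recursion).** Put $Q_0(v)=v$. For $j=1,\dots,J$, let

$$R_{j-1}(v)=\int_0^1\nabla Q_{j-1}(sv)\,ds,\qquad Q_j(v)=Q_{j-1}(0)+R_{j-1}(v)S_j(v), \tag{3.2}$$

where $\nabla$ denotes the Jacobian.

**Step 4 (output).** Let $\tilde\theta=a+wQ_J(0)$ and $\hat\theta_i=\mathrm{proj}_{\Theta^+}(\tilde\theta)$. We estimate $\bar\theta=N^{-1}\sum_i\theta_i$ by $\hat\theta=N^{-1}\sum_i\hat\theta_i$.

To understand Step 3, let $\Delta=(\theta_i-a)/w$. The moment restriction makes $S_j(\Delta)$ nearly unbiased for $\Delta$, given the past. Since $Q_{j-1}(v)=Q_{j-1}(0)+R_{j-1}(v)v$, the sequence $Q_j(\Delta)$ is nearly a martingale started at $\Delta$. Meanwhile the nonconstant coefficients of $Q_j$ decay geometrically, so $Q_J(\Delta)$ is close to the observable $Q_J(0)$. All the polynomials have degree $O(\log^2T)$.

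### 3.2 Asymptotic Theory

Below, $C$ and $c$ are positive constants that depend only on $(d,r,m,B,L,\kappa,\tau)$.

**Theorem 3.1.** *Under Assumption 2.1, for all $T\ge2$,*

$$|\mathbf E(\hat\theta_i-\theta_i)|\le Cb_T,\qquad \|\hat\theta_i-\theta_i\|_{L^p}\le CT^{-1/2}.$$

*If Assumption 2.2 also holds, then for all $N\ge1$,*

$$\|\hat\theta-\bar\theta\|_{L^2}\le C\{(NT)^{-1/2}+b_T\}.$$

The theorem covers the average of heterogeneous coefficients as well as a common coefficient. By Markov's inequality, it also gives confidence intervals of this length under arbitrary network feedback.

For normal inference, let $\beta_*$ be a nonrandom coordinate of $\theta_i$ that is common to all units. Let $\hat\beta_{*i}$ and $\hat\beta_*$ be the corresponding coordinates of $\hat\theta_i$ and $\hat\theta$, and put $\hat s^2=N^{-2}\sum_i(\hat\beta_{*i}-\hat\beta_*)^2$. Define also the Jacobian and the score on the main block:

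$$H_i=\frac1{n_1}\sum_{t\in I_1}\nabla\bar\psi_{it}(\theta_i),\qquad\xi_i=\frac1{n_1}\sum_{t\in I_1}\psi_{it}(\theta_i).$$

**Theorem 3.2.** *Suppose that Assumption 2.1 holds.*

*(i) Suppose that the units are independent and that, for $0\le t\le T-m$,*

$$\mathbf E_t\sum_{u=t+1}^{t+m}\psi_{iu}(\theta_i)\psi_{iu}(\theta_i)^\top\succeq I/L. \tag{3.3}$$

*If $N\to\infty$ and $N=o(T^{r-1}\log^rT)$, then along every sequence of such models,*

$$(\hat\beta_*-\beta_*)/\hat s\to_dN(0,1)\quad\text{and}\quad P\{\hat s\le C(NT)^{-1/2}\}\to1 .$$

*(ii) Suppose that Assumption 2.2 holds and $T\ge T_0$. Write $\Gamma_i$ for the matrix $\Gamma$ of unit $i$, and let $\epsilon_T=\max_i(\mathbf E\|I-\Gamma_iH_i\|^2)^{1/2}+T^{-\sigma/4}$. Then*

$$\Big\|\hat\theta-\bar\theta+\frac1N\sum_i\Gamma_i\xi_i\Big\|_{L^2}\le C\{\epsilon_T(NT)^{-1/2}+b_T\}.$$

Part (ii) describes the cost of removing the bias. Suppose that the pilot data forecast $H_i^{-1}$ consistently, and that $N=o(T^{r-1}\log^rT)$. Then $\hat\theta$ is first-order equivalent to the average of the usual linearized unit-level estimators, computed on a fraction $1-\kappa$ of the sample. The constant $\kappa$ can be arbitrarily small.

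### 3.3 Sharpness of the Rates

**Theorem 3.3.** *There is a constant $L_0=L_0(d,r,\tau)$ with the following property. For $L\ge L_0$, $N\ge1$ and $T\ge2$, the class $\mathcal Q$ contains two structures with i.i.d. units that have the same distribution of observed data, and whose first slope coefficients are $0$ and $\delta\ge cb_T$. The first regressor can be either an i.i.d. random sign or the lagged outcome.*

For a distribution $P$ of the observed data, let $\mathcal B(P)$ be the set of slopes of the structures in $\mathcal Q$ that generate $P$. This is the identified set.

**Theorem 3.4.** *Let $L\ge L_0$.*

*(i) For all $N\ge1$ and $T\ge2$,* $\ cb_T\le\sup_P\operatorname{diam}\mathcal B(P)\le Cb_T$.

*(ii) For all $N\ge1$ and $T\ge2$, with the infimum taken over all estimators,*

$$c\{(NT)^{-1/2}+b_T\}\le\inf_{\check\beta}\sup_{\mathcal Q}\|\check\beta-\beta\|_{L^2}\le C\{(NT)^{-1/2}+b_T\}.$$

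*(iii) Let $N\to\infty$, and consider the structures in $\mathcal Q$ with independent units. The condition $N=o(T^{r-1}\log^rT)$ is necessary and sufficient for the existence of statistics $\check\beta_1,\check s$ and a constant $C'$ such that, along every sequence of these structures,*

$$(\check\beta_1-\beta_1)/\check s\to_dN(0,1)\quad\text{and}\quad P\{0<\check s\le C'(NT)^{-1/2}\}\to1.$$

Part (i) is a worst-case statement, and particular distributions may identify $\beta$ more precisely.

## 4. Conclusion

Under sequential moment restrictions with unrestricted feedback, the bias caused by fixed effects can be reduced to order $(T\log T)^{-r/2}$ while the variance keeps its parametric order. Dynamic quantile regression shows that no further reduction is possible in general, however many units are observed.

Our analysis has limits. Every unit must be informative about its own parameter, and unrestricted time effects are not covered. The tuning constants depend on the bounds in Assumption 2.1. They are chosen for the proofs, and we have not studied finite sample performance.

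---

# Supplemental Note

## A. Mathematical Proofs

We use three published inequalities.

- *Rosenthal* (Hall and Heyde, 1980, Theorem 2.12). For martingale differences $X_t$ and $p\ge2$,
$$\mathbf E\Big|\sum_t X_t\Big|^p\le C_p\Big\{\mathbf E\Big(\sum_t\mathbf E_{t-1}|X_t|^2\Big)^{p/2}+\sum_t\mathbf E|X_t|^p\Big\}.$$
We apply it coordinatewise and conditionally.
- *Jackson* (DeVore and Lorentz, 1993, Chapter 7). For $k\ge r$, every $f\in C^r[-1,1]$ is within $C_rk^{-r}[f]_r$ of a polynomial of degree at most $k$, in the supremum norm.
- *Brascamp and Lieb* (1976). A density on an interval with $(-\log f)''\ge n$ has variance at most $1/n$.

### A.1 Upper Bounds

**Lemma A.1.** *Every structure in $\mathcal Q$ satisfies Assumption 2.1 and (3.3), with $L$ replaced by a constant depending only on $(d,r,B,L,\tau)$.*

**Proof.** Put $g_{it}=G_{it}-\tau$ and $v=z_{it}^\top(\vartheta-\theta_i)$. Then $\bar\psi_{it}(\vartheta)=z_{it}g_{it}(v)$, which gives (i) and (iii). The function $\psi$ is bounded, and

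$$\mathbf E_{t-1}|\psi_{it}(\vartheta)-\psi_{it}(\theta_i)|^2=|z_{it}|^2|g_{it}(v)|\le L^3|v|.$$

This gives (ii). By monotonicity and (Q2), $vg_{it}(v)\ge cv^2$ on the bounded range of $v$, so (iv) follows from (Q3). Finally, $\mathbf E_{t-1}\psi_{it}(\theta_i)\psi_{it}(\theta_i)^\top=\tau(1-\tau)z_{it}z_{it}^\top$, and (Q3) gives (3.3). ∎

**Lemma A.2.** *Let $k\ge r$. The operator $\Pi$ reproduces affine functions and has the following properties.*

*(a) $\int|\mathsf K(v,u)|\,\mu(du)\le3^d$ for $v\in[-1,1]^d$.*

*(b) The norms of the monomial coefficients of $\Pi\varphi$ sum to at most $9^{dk}\int|\varphi|\,d\mu$.*

*(c) $|\Pi\varphi-\varphi|\le Ck^{-r}[\varphi]_r$ on $[-1,1]^d$.*

**Proof.** Let $d=1$. Orthogonality of the $\mathsf T_n$ shows that $\Pi$ reproduces polynomials of degree at most $k$. After the substitution $u=\cos x$, $\Pi$ is convolution with $2F_{2k}-F_k$, where $F_k$ is the Fejér kernel with multipliers $(1-|n|/k)_+$. This gives (a).

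The recursion $\mathsf T_{n+1}=2v\mathsf T_n-\mathsf T_{n-1}$ shows that the absolute coefficients of $\mathsf T_n$ sum to at most $3^n$. Since $1+2\sum_{n=1}^{2k-1}3^n\le9^k$, we get (b). Part (c) follows from (a), reproduction and Jackson's inequality.

For general $d$, the bounds in (a) and (b) multiply across coordinates. For (c), let $\Pi_l$ act on coordinate $l$, and use $I-\Pi=\sum_l\Pi_1\cdots\Pi_{l-1}(I-\Pi_l)$. ∎

Write a polynomial $Q:\mathbf R^d\to\mathbf R^d$ as $Q(v)=\sum_nQ^{[n]}v^{\otimes n}$. Here $Q^{[n]}$ is the unique $d\times d^n$ matrix representing the part of degree $n$ that is invariant under permutations of the tensor factors. Define

$$\|Q\|_*=\sum_{n\ge0}\|Q^{[n]}\|,\qquad\|Q\|_+=\sum_{n\ge1}\|Q^{[n]}\|.$$

Any other representing matrix has norm at least $\|Q^{[n]}\|$. Indeed, multiplying it by the orthogonal projection onto symmetric tensors gives $Q^{[n]}$. In particular, $\|Q\|_*$ is at most the sum of the norms of the monomial coefficients of $Q$.

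**Lemma A.3.** *In (3.2), $Q_j(v)=Q_j(0)+R_j(v)v$, and $\|R_j(v)\|\le\|Q_j\|_+$ for $|v|\le1$. Moreover,*

$$\|Q_j\|_+\le\|Q_{j-1}\|_+\|S_j\|_* .$$

**Proof.** Differentiation and integration give $R_j(v)x=\sum_{n\ge1}Q_j^{[n]}(v^{\otimes(n-1)}\otimes x)$. This proves the first two claims. The polynomial $R_{j-1}S_j$ is a sum of terms represented by the matrices $Q_{j-1}^{[n]}(I\otimes S_j^{[l]})$, with $n\ge1$ and $l\ge0$. Each has norm at most $\|Q_{j-1}^{[n]}\|\|S_j^{[l]}\|$. Summing over $n$ and $l$ proves the last claim. ∎

Until the end of Lemma A.6 we fix a unit, write $\theta=\theta_i$, and assume that Assumption 2.1 holds and $T\ge T_0$. In Lemmas A.4 and A.5, the constants $c$, $C$ and $C_1$ do not depend on $A$, whereas $T_0$ may. By the definition of the blocks,

$$\ell\ge cT/J,\qquad n_j\ge cT/j^2,\qquad n_jw^2\ge cA^2. \tag{A.1}$$

The next lemma combines the recursion of Robbins and Monro (1951) with the median device of Nemirovski and Yudin (1983).

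**Lemma A.4.** *For some $C_1$, the event $\mathcal E=\{|a-\theta|\le C_1\sqrt{J/T}\}$ has probability at least $1-e^{-J/8}$.*

**Proof.** Within a pilot block, let $D_s$ be the expectation of $|\vartheta_s-\theta|^2$ given the past of the block. The projection is nonexpansive, so Assumption 2.1(ii) and (iv) give

$$D_{s+1}\le\Big(1-\frac2{s+1}\Big)D_s+\frac{m^2L^4}{(s+1)^2}.$$

By induction, $D_s\le m^2L^4/s$ for $s\ge1$. Hence each final iterate has error above $2mL^2/\sqrt\ell$ with conditional probability at most $1/4$. By the Azuma–Hoeffding inequality, the probability that this happens in at least half of the blocks is at most $e^{-J/8}$. Otherwise every coordinate of $a-\theta$ is at most $2mL^2/\sqrt\ell$ in absolute value. Now use (A.1). ∎

The event $\mathcal E$ is determined before $I_1$ begins, and we work on it. Then $\Delta=(\theta-a)/w$ satisfies $|\Delta|\le C_1/A$. We take $A$ so large that $|\Delta|\le1$ and $n_jw^2\ge1$. We take $T_0$ so large that $k\ge r$ and $(\sqrt d+1)w\le1/L$. Thus Assumption 2.1(iii) applies at $a+wu$ for every $u\in[-1,1]^d$.

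Put $\bar\varphi_t(u)=\bar\psi_t(a+wu)$ and $h_t=\nabla\bar\psi_t(\theta)$. Decompose

$$\varphi_t(u)=\psi_t(\theta)+wh_t(u-\Delta)+\zeta_t(u)+\nu_t(u),$$

where $\zeta_t(u)=\varphi_t(u)-\bar\varphi_t(u)-\psi_t(\theta)$ and $\nu_t(u)=\bar\varphi_t(u)-wh_t(u-\Delta)$. By Assumption 2.1(i)–(iii), uniformly in $u$,

$$\mathbf E_{t-1}\zeta_t(u)=0,\quad\mathbf E_{t-1}|\zeta_t(u)|^2\le Cw,\quad\mathbf E_{t-1}|\zeta_t(u)|^p\le C,\quad|\nu_t(u)|\le Cw^{1+\sigma}. \tag{A.2}$$

Let $H^{(j)}$ and $\xi^{(j)}$ be the averages of $h_t$ and $\psi_t(\theta)$ over $I_j$. Since $\Pi$ reproduces affine functions,

$$S_j(v)=(I-\Gamma_jH^{(j)})v+\Gamma_jH^{(j)}\Delta-\Gamma_j\xi^{(j)}/w-\Gamma_jY_j(v), \tag{A.3}$$

where

$$Y_j=\Pi\Big[\frac1{wn_j}\sum_{t\in I_j}(\zeta_t+\nu_t)\Big].$$

Write $\langle\cdot\rangle_j$ for the $L^p$ norm conditional on the past of block $I_j$. Let $\varrho=1-1/(4m^2L^4)$.

**Lemma A.5.** *If $A$ and then $T_0$ are large enough, the following hold on $\mathcal E$:*

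$$\langle\|Y_j\|_*\rangle_j\le T^{-\sigma/4}\quad(j\ge1),\qquad\langle\|S_j\|_*\rangle_j\le\varrho\quad(j\ge2).$$

**Proof.** Rosenthal's inequality, (A.2), $n_j\ge w^{-2}$ and $p>4$ give

$$\Big\langle\frac1{wn_j}\sum_{t\in I_j}\zeta_t(u)\Big\rangle_j\le C\{(wn_j)^{-1/2}+w^{-1}n_j^{-1+1/p}\}\le Cw^{1/2}.$$

By Lemma A.2(b) and Minkowski's inequality, $\langle\|Y_j\|_*\rangle_j\le C9^{dk}w^\sigma$. Since $9^{dk}\le T^{0.22\sigma}$ and $w^\sigma=(A^2J/T)^{\sigma/2}$, the first claim follows.

Let $j\ge2$. Take $\vartheta=\theta+sv$ in Assumption 2.1(iv), divide by $s^2$, and let $s\to0$. Dominated convergence gives

$$v^\top\Big(\mathbf E_t\sum_{u=t+1}^{t+m}h_u\Big)v\ge|v|^2/L.$$

Split $I_j$ into windows of length $m$. Let $\bar H$ be obtained from $H^{(j)}$ by replacing each window sum with its conditional expectation at the start of the window. Then $v^\top\bar Hv\ge|v|^2/(mL)$ and $\|\bar H\|\le L$, so

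$$\|I-\gamma\bar H\|^2\le1-\frac{2\gamma}{mL}+\gamma^2L^2=1-\frac1{m^2L^4}.$$

Both $H^{(j)}-\bar H$ and $\xi^{(j)}$ are averages of martingale differences. By Rosenthal's inequality, their conditional $L^p$ norms are at most $Cn_j^{-1/2}$. Substituting into (A.3), and using (A.1) and $|\Delta|\le C_1/A$, we obtain

$$\langle\|S_j\|_*\rangle_j\le1-\frac1{2m^2L^4}+\frac CA+Cn_j^{-1/2}+T^{-\sigma/4}.$$

This is at most $\varrho$ when $A$ and then $T_0$ are large. ∎

We now fix $A$, large enough that also $e^{-J/8}\le T^{-p}$ and $\varrho^J\le T^{-p}$. From here on, constants may depend on $A$.

Since $Q_1=S_1$, (A.3) gives $\|Q_1\|_+\le\|I-\Gamma H^{(1)}\|+\|Y_1\|_*/\gamma$. By Lemmas A.3 and A.5 and iterated conditioning,

$$\big\|1_{\mathcal E}\|Q_j\|_+\big\|_{L^p}\le C\varrho^j\quad(j\ge0),\qquad\big\|1_{\mathcal E}\|Q_j\|_+\big\|_{L^2}\le C\varrho^j\epsilon_T\quad(j\ge1). \tag{A.4}$$

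Define

$$e_t=\psi_t(\theta)+\Pi\zeta_t(\Delta),\qquad M=-1_{\mathcal E}\sum_{j=1}^J\frac{R_{j-1}(\Delta)\Gamma_j}{n_j}\sum_{t\in I_j}e_t. \tag{A.5}$$

By Lemma A.2(a), (A.2) and Minkowski's inequality, on $\mathcal E$ we have

$$\mathbf E_{t-1}e_t=0,\qquad\mathbf E_{t-1}|e_t|^p\le C,\qquad\mathbf E_{t-1}|\Pi\zeta_t(\Delta)|^2\le Cw. \tag{A.6}$$

The matrix $R_{j-1}(\Delta)\Gamma_j$ is determined before $I_j$ begins. Hence $M$ is a sum of martingale differences.

**Lemma A.6.** *We have $\hat\theta_i-\theta=M+U$, where $\|M\|_{L^p}\le CT^{-1/2}$ and $\|U\|_{L^2}\le Cb_T$. Moreover, $\|\hat\theta_i-\theta\|_{L^p}\le CT^{-1/2}$.*

**Proof.** By (3.2) and Lemma A.3,

$$Q_j(\Delta)-Q_{j-1}(\Delta)=R_{j-1}(\Delta)(S_j(\Delta)-\Delta).$$

Sum over $j$, and use $Q_0(\Delta)=\Delta$, (3.1) and $\tilde\theta-\theta=w(Q_J(0)-\Delta)$. This gives the identity

$$\tilde\theta-\theta=-\sum_{j=1}^J\frac{R_{j-1}(\Delta)\Gamma_j}{n_j}\sum_{t\in I_j}\Pi\varphi_t(\Delta)-w\{Q_J(\Delta)-Q_J(0)\}. \tag{A.7}$$

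We have $\Pi\varphi_t(\Delta)=e_t+\Pi\bar\varphi_t(\Delta)$. On $\mathcal E$, $\bar\varphi_t(\Delta)=\bar\psi_t(\theta)=0$ and $[\bar\varphi_t]_r\le Lw^r$. Lemma A.2(c) therefore yields

$$|\Pi\bar\varphi_t(\Delta)|\le C(w/k)^r\le Cb_T.$$

It follows from (A.7), Lemma A.3 and (A.4) that

$$\|1_{\mathcal E}(\tilde\theta-\theta)-M\|_{L^p}\le Cb_T\sum_j\varrho^j+Cw\varrho^J\le Cb_T.$$

Rosenthal's inequality within each block, together with (A.1), (A.4) and (A.6), gives

$$\|M\|_{L^p}\le C\sum_j\varrho^jn_j^{-1/2}\le CT^{-1/2}.$$

Consequently $\|1_{\mathcal E}(\tilde\theta-\theta)\|_{L^p}\le CT^{-1/2}$.

The projection onto $\Theta^+$ does not increase the distance to $\theta$, and it changes $\tilde\theta$ only if $|\tilde\theta-\theta|>1$. Thus

$$\mathbf E\,1_{\mathcal E}|\hat\theta_i-\tilde\theta|^2\le\mathbf E\,1_{\mathcal E}|\tilde\theta-\theta|^p\le CT^{-r-1}\le Cb_T^2.$$

Finally, $|\hat\theta_i-\theta|\le C$ always, and $P(\mathcal E^c)\le T^{-p}$. The bounds on $U$ and $\hat\theta_i-\theta$ follow. ∎

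**Proof of Theorem 3.1.** For $T<T_0$ the claims follow from the boundedness of $\Theta$. For $T\ge T_0$, the first two claims follow from Lemma A.6 and $\mathbf EM_i=0$.

In (A.5), $e_{it}$ is a conditionally centered function of $O_{it}$ and of $\mathcal F_{t-1}$-measurable variables, and its coefficient is $\mathcal F_{t-1}$-measurable. Terms from different periods are orthogonal by the martingale property. Terms from different units in the same period are orthogonal by Assumption 2.2. Hence

$$\mathbf E\Big|\frac1N\sum_iM_i\Big|^2=\frac1{N^2}\sum_i\mathbf E|M_i|^2\le\frac C{NT}.$$

Since $\|N^{-1}\sum_iU_i\|_{L^2}\le Cb_T$, the last claim follows. ∎

**Proof of Theorem 3.2.** (i) The growth condition says that $\sqrt{NT}\,b_T\to0$, and it implies $T\to\infty$. Let $\iota$ be the unit vector selecting $\beta_*$.

By martingale orthogonality, $\|\iota^\top M_i\|_{L^2}$ is at least the norm of the contribution of $I_1$, where $R_0=I$. By (3.3) and $|\Gamma^\top\iota|\ge\gamma$, the part of that contribution due to $\psi_t(\theta)$ has norm at least $cT^{-1/2}$. By (A.6), the part due to $\Pi\zeta_t(\Delta)$ has norm at most $C(w/T)^{1/2}$. Since $w\to0$ and $b_T=o(T^{-1/2})$, Lemma A.6 shows that $\operatorname{Var}(\hat\beta_{*i})\ge c/T$ for large $T$.

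The variables $X_i=\sqrt T(\hat\beta_{*i}-\beta_*)$ are therefore independent and satisfy

$$\operatorname{Var}X_i\ge c,\qquad\mathbf EX_i^4\le C,\qquad\sqrt N\max_i|\mathbf EX_i|\to0.$$

Lyapunov's theorem gives $\sum_iX_i/(\sum_i\operatorname{Var}X_i)^{1/2}\to_dN(0,1)$. Chebyshev's inequality gives $NT\hat s^2-N^{-1}\sum_i\operatorname{Var}X_i\to_P0$. Both claims follow.

(ii) From (A.5),

$$M_i+\Gamma_i\xi_i=1_{\mathcal E^c}\Gamma_i\xi_i-1_{\mathcal E}\frac{\Gamma_i}{n_1}\sum_{t\in I_1}\Pi\zeta_t(\Delta)-1_{\mathcal E}\sum_{j\ge2}\frac{\gamma R_{j-1}(\Delta)}{n_j}\sum_{t\in I_j}e_t .$$

By (A.4) and (A.6), its $L^2$ norm is at most $CT^{-1/2}(T^{-p/2}+w^{1/2}+\epsilon_T)\le CT^{-1/2}\epsilon_T$. These vectors are orthogonal across units, by the argument in the proof of Theorem 3.1. Average them and add $N^{-1}\sum_iU_i$. ∎

### A.2 Lower Bounds

Let $c_0=\min\{\tau,1-\tau\}/4$. Fix three infinitely differentiable functions:

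- a distribution function $F$, supported in $[-1,1]$, with $F(y)=\tau+y$ on $[-2c_0,2c_0]$;
- a function $V$ that equals one on $[-c_0,c_0]$ and vanishes outside $[-2c_0,2c_0]$;
- a function $\omega$ of period one, with $\omega(0)=0$ and $\omega=1$ on $[1/4,3/4]$.

Put $K=\max|V'|$ and $a_0=1/(8K)$. Then $K\ge1/c_0$, so $a_0\le c_0/8$. For a large constant $D\ge100K^2$, depending only on $(r,\tau)$, set

$$n=DT,\qquad h=(rn\log n)^{-1/2},\qquad\delta=h^r,\qquad\chi(y)=V(y)\,\omega(y/h).$$

Note that $\delta\ge cb_T$ for all $T\ge2$. Define two interlaced lattices,

$$\mathcal A_j=\{\alpha\in h(\mathbf Z+j/2):|\alpha|\le a_0\},\qquad j=0,1.$$

For $\eta\in[-2K,2K]^s$ with $0\le s\le T$, let

$$\Phi_\eta(\alpha)=e^{-n\alpha^2/2}\prod_{l=1}^s(1+\alpha\eta_l).$$

This function is positive on $[-a_0,a_0]$, where $|\alpha\eta_l|\le1/4$. Let $\mathsf m(\eta)$ be the mean of the density proportional to $\Phi_\eta$ on that interval. Let $\mathsf m_j(\eta)$ be the mean of the probability mass function proportional to $\Phi_\eta$ on $\mathcal A_j$.

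**Lemma A.7.** *If $D$ is large enough, then for all $T\ge2$ and all such $\eta$,*

$$|\mathsf m_j(\eta)-\mathsf m(\eta)|\le\delta/4,\qquad|\partial\mathsf m(\eta)/\partial\eta_l|\le2/n.$$

**Proof.** The derivative equals the covariance of $\alpha$ and $\alpha/(1+\alpha\eta_l)$. The latter function is 2-Lipschitz on $[-a_0,a_0]$, so the covariance is at most $2\operatorname{Var}\alpha$ in absolute value. Since $(-\log\Phi_\eta)''\ge n$, the Brascamp–Lieb inequality gives the second claim.

For the first claim, let $f$ be either of the entire functions $\Phi_\eta(z)$ and $z\Phi_\eta(z)$. Write $z=\alpha+\mathrm iy$, so that $|1+z\eta_l|^2=(1+\alpha\eta_l)^2+y^2\eta_l^2$. If $|\alpha|\le a_0$, this gives

$$|1+z\eta_l|\le(1+\alpha\eta_l)e^{4K^2y^2}.$$

If $|\alpha|>a_0$, then $2K|\alpha|\le16K^2\alpha^2$, and

$$|1+z\eta_l|\le e^{2K|\alpha|+2K^2(\alpha^2+y^2)}\le e^{18K^2\alpha^2+2K^2y^2}.$$

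Using $K^2T\le n/100$ and $\max\{1,|z|\}\le e^{|z|^2/2}$, we obtain

$$|f(\alpha+\mathrm iy)|\le2e^{ny^2}\Omega(\alpha),\qquad\Omega(\alpha)=\begin{cases}\Phi_\eta(\alpha),&|\alpha|\le a_0,\\ e^{-n\alpha^2/4},&|\alpha|>a_0.\end{cases} \tag{A.8}$$

Let $Z=\int_{-a_0}^{a_0}\Phi_\eta$. Since $\Phi_\eta\ge1/2$ on $[-1/n,1/n]$, we have $Z\ge1/n$. The integral of $\Omega$ over $|\alpha|>a_0$ is at most $Ce^{-na_0^2/8}$. The same bound holds for $h$ times its sum over the points of $h(\mathbf Z+j/2)$ in that region. In particular, $\int\Omega\le2Z$ for large $D$.

In the Fourier integral $\hat f(\xi)=\int f(\alpha)e^{-\mathrm i\xi\alpha}d\alpha$, shift the contour to $y=-\xi/(2n)$. By (A.8), $|\hat f(\xi)|\le4Ze^{-\xi^2/(4n)}$. At $\xi=2\pi l/h$, this bound equals $4Zn^{-\pi^2rl^2}$. The Poisson summation formula and the tail bounds now give

$$\Big|h\sum_{\alpha\in\mathcal A_j}f(\alpha)-\int_{-a_0}^{a_0}f\Big|\le CZ\big(n^{-\pi^2r}+ne^{-na_0^2/8}\big)\le\frac{Z\delta}{16},$$

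where the last inequality holds for all $n\ge D$ when $D$ is large. Apply this to the numerator and the denominator of $\mathsf m_j(\eta)$. Since $|\mathsf m(\eta)|\le1$, the ratio differs from $\mathsf m(\eta)$ by at most $\delta/4$. ∎

**Proof of Theorem 3.3.** We construct one unit and take independent copies. Let $x_t$ be the first regressor. It is either an independent random sign or $y_{t-1}$, with $y_0=0$. Any other regressors are independent random signs with zero coefficients. The $\sigma$-field $\mathcal F_t$ is generated by $\alpha$, the outcomes up to $t$ and the regressors up to $t+1$.

*Construction.* In structure $j\in\{0,1\}$, draw $\alpha$ from $\mathcal A_j$ with probabilities proportional to $e^{-n\alpha^2/2}$. We define functions of the observed history recursively. Given $\eta^j=(\eta_1^j,\dots,\eta_{t-1}^j)$ for $j=0,1$, put

$$g_t=\mathsf m_0(\eta^0)-\mathsf m_1(\eta^1),\qquad u_t=\delta x_t-g_t.$$

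In structure $j$, let the distribution function of $y_t$ given $\mathcal F_{t-1}$ be

$$F_t^j(y\mid\alpha)=F(y)-(\alpha+jg_t)V(y)-u_t\chi(y). \tag{A.9}$$

After observing $y_t$, put

$$\eta_t^j=\frac{-V'(y_t)}{1-jg_tV'(y_t)-u_t\chi'(y_t)}.$$

*The construction is well defined.* We show by induction that $|g_t|\le\delta$ along every history. Suppose that this holds in some period $s$. Then $|u_s|\le2\delta$. For large $D$,

$$|g_sV'|+|u_s\chi'|\le Ch^{r-1}\le1/4.$$

Also $|\alpha V'|\le1/8$. The derivative of (A.9) therefore lies in $[1/2,3/2]$ on $[-2c_0,2c_0]$, and it equals $F'$ elsewhere. So (A.9) is a distribution function supported in $[-1,1]$. Furthermore,

$$|\eta_s^j|\le2K,\qquad|\eta_s^0-\eta_s^1|\le2K^2\delta.$$

If these bounds hold for all $s<t$, then Lemma A.7 gives

$$|g_t|\le\frac\delta2+|\mathsf m(\eta^0)-\mathsf m(\eta^1)|\le\frac\delta2+T\cdot\frac2n\cdot2K^2\delta\le\delta.$$

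The same calculation applies at $t=1$, where there are no earlier periods. This completes the induction.

*The observed distributions agree.* As a function of $\alpha$, the density of (A.9) at $y_t$ is proportional to $1+\alpha\eta_t^j$. The regressors carry no further information about $\alpha$. Hence, in structure $j$, the posterior of $\alpha$ given the observed history is proportional to $\Phi_{\eta^j}$ on $\mathcal A_j$, and it has mean $\mathsf m_j(\eta^j)$.

Averaging (A.9) over this posterior shows that the distribution function of $y_t$ given the observed history is

$$F(y)-\mathsf m_0(\eta^0)V(y)-u_t\chi(y)$$

in both structures. The regressors follow the same rule in both. The observed data thus have the same distribution.

*The slopes differ.* For $\alpha\in\mathcal A_0$ we have $V(\alpha)=1$ and $\chi(\alpha)=0$, so $F_t^0(\alpha\mid\alpha)=\tau$. For large $D$ we have $\delta\le\min\{h/4,c_0/4\}$. For $\alpha\in\mathcal A_1$, it follows that $V=\chi=1$ at $\alpha+\delta x_t$. Therefore

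$$F_t^1(\alpha+\delta x_t\mid\alpha)=\tau+\delta x_t-g_t-u_t=\tau.$$

So (2.1) holds with slope $0$ in the first structure and slope $\delta$ in the second.

*Both structures belong to $\mathcal Q$.* Condition (Q1) is immediate. The $C^r$ norm of $u_t\chi$ is at most $C\delta h^{-r}=C$. The conditional quantile lies in $[-c_0/2,c_0/2]$, and the density is at least $1/2$ on $[-2c_0,2c_0]$. This gives (Q2). For either choice of regressor, $x_{t+2}$ is bounded and its variance given $\mathcal F_t$ is bounded away from zero. Hence $\mathbf E_tz_{t+2}z_{t+2}^\top\succeq cI$, which gives (Q3). All these constants depend only on $(d,r,\tau)$. ∎

**Proof of Theorem 3.4.** Let $\hat\beta$ be the vector of slope coordinates of $\hat\theta$, computed with the default $\Gamma$.

(i) By Lemma A.1 and Theorem 3.1, every element of $\mathcal B(P)$ is within $Cb_T$ of $\mathbf E_P\hat\beta$, which depends only on $P$. This gives the upper bound. The lower bound is Theorem 3.3.

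(ii) The upper bound is Theorem 3.1. Under one of the two structures of Theorem 3.3, any estimator has $L^2$ error at least $\delta/2\ge cb_T$.

For the other term, let $\alpha_i=0$, and let the regressors be independent random signs. Let the errors be i.i.d. normal with variance one and $\tau$-quantile zero. These structures belong to $\mathcal Q$ if $L_0$ is large enough. Take the first slope to be $0$ or $(NT)^{-1/2}$, and the others to be zero. The two distributions have Kullback–Leibler divergence $1/2$, so their total variation distance is at most $1/2$ by Pinsker's inequality. Under one of them, any estimator errs by at least $(NT)^{-1/2}/2$ with probability at least $1/4$. Combining the two bounds proves (ii).

(iii) Sufficiency follows from Lemma A.1 and Theorem 3.2(i). If the growth condition fails, then along a subsequence $\delta\ge c'(NT)^{-1/2}$ for some $c'>0$. Under the common observed distribution of Theorem 3.3, both $\check\beta_1/\check s$ and $(\check\beta_1-\delta)/\check s$ would converge in law to $N(0,1)$. Yet the first exceeds the second by at least $c'/C'$ with probability tending to one. This is a contradiction. ∎
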